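\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Ht}{\tilde H}
\newcommand{\De}{\Delta}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}

\begin{document}
\title{Topological properties of the positive flats of a matroid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Mikhalkin and Ziegler conjectured that if the elements of a matroid of rank $r$ are given generic real weights with sum zero, then the order complex of the flats of positive weight is homotopy equivalent to a wedge of $(r-2)$-spheres. Adiprasito and Bj\"orner announced a proof and based their Lefschetz theorems for smooth tropical varieties on it. We show that the conjecture is false. A binary matroid with eight elements gives the real projective plane, every finite abelian group occurs as the homology in dimension $r-3$, and there is a counterexample representable over $\Q$. On the other hand, we use the Hodge--Riemann relations to prove that the complex is Cohen--Macaulay over $\Q$ for every matroid, even when the weight is replaced by a submodular function. As a consequence, the tropical Lefschetz hyperplane theorem holds with rational coefficients and fails with integer coefficients. We also bound the M\"obius function by the beta invariant.
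\end{abstract}

\section{Orders, weights, and positive flats}

Las Vergnas~\cite{LV} used the activities defined by a linear order on a matroid to turn its bases into a lattice, and he noticed that the M\"obius function was often zero. Blok and Sagan~\cite{BS} explained this by finding the homotopy type of the lattice. Their computations rest on a principle developed by Bj\"orner~\cite{Bj92}: an order on the ground set produces shellings, so the complexes involved are wedges of spheres, and activities count the spheres.

A linear order can be encoded by rapidly decreasing real weights. For general weights the corresponding question comes from tropical geometry. In 2008, Mikhalkin and Ziegler conjectured that the flats of positive weight still form a wedge of spheres (see~\cite{AB}). This would extend the theorems of Folkman~\cite{Fo} on geometric lattices and of Wachs and Walker~\cite{WW} on geometric semilattices. The case of rank three is due to Pinchasi and Ziegler (see~\cite{AB}). In 2014, Adiprasito and Bj\"orner~\cite{AB} announced a proof in all ranks, derived tropical Lefschetz theorems from it, and asked whether the complex is always shellable. Their statement is still cited as a theorem, and their question as open; see for example~\cite{BDNPP}.

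We will show that the conjecture is false, and that it becomes true when homotopy is replaced by rational homology. In particular, the statement in~\cite{AB} is incorrect as it stands, and we use no results from that paper. The remainder of this section gives the definitions and a counterexample that can be checked by hand. In Section~\ref{s:complex} we build a cochain complex out of Chow rings. Section~\ref{s:van} uses it to prove that the flats on which a submodular function is nonnegative form a Cohen--Macaulay poset over $\Q$, provided they include the bottom and top flats. In Section~\ref{s:tor} we show that arbitrary torsion can occur. Section~\ref{s:app} has applications to the M\"obius function and to tropical varieties, and we end with some open problems.

Throughout, $M$ is a loopless matroid of rank $r\ge2$ on $E$, and $d=r-1$. A flat is \emph{proper} if it is neither $\emptyset$ nor $E$. A function $f:2^E\to\R$ is \emph{submodular} if
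\[
f(I)+f(J)\ge f(I\cap J)+f(I\cup J)
\]
for all $I,J$, and \emph{strictly} so if the inequality is strict whenever $I$ and $J$ are incomparable. Call $f$ \emph{admissible} if it is submodular and $f(\emptyset),f(E)\ge0$. In that case let
\[
L_f=\{F\ :\ F\mbox{ is a flat and }f(F)\ge0\},
\]
ordered by inclusion. Let $\De_f$ be the order complex of $L_f-\{\emptyset,E\}$. Its reduced Euler characteristic is the M\"obius function $\mu(L_f)$.

A \emph{weight} $\om:E\to\R$ defines the submodular function $\om(I)=\sum_{e\in I}\om(e)$. We say that $\om$ is \emph{balanced} if $\emptyset$ and $E$ are precisely the subsets of weight zero. The filtered geometric lattices of~\cite{AB} come from $f=\om-t$ with $t\le\min\{0,\om(E)\}$.

\begin{conj}[Mikhalkin and Ziegler]\label{MZ}
If $\om$ is balanced then $\De_\om$ is $(r-3)$-connected, and so is homotopy equivalent to a wedge of $(r-2)$-spheres.
\end{conj}

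The following lemma shortens computations.

\begin{lem}\label{retract}
Let $\om$ be balanced and let $P$ be the set of elements of positive weight. Then $\De_\om$ is homotopy equivalent to the order complex of those proper flats of positive weight which are spanned by subsets of $P$.
\end{lem}
\begin{proof}
If $\om(F)>0$, then the closure of $F\cap P$ is contained in $F$ and has weight at least $\om(F)$. An order-preserving map of a poset to itself which is comparable to the identity is a homotopy equivalence onto its image~\cite[Section 10]{Bj95}.
\end{proof}

We give two examples. The first shows how activities fit in. Let $E=\{1,\ldots,n\}$. An element $e$ outside a base $B$ is \emph{externally active} if it is the least element of the circuit in $B\cup e$. The bases with no such element are the atoms of Las Vergnas' external lattice.

\begin{prop}\label{lex}
Let $1\in P\subseteq E$, and put $\om(e)=2^{-e}$ for $e\in P$ and $\om(e)=-2^{-e}$ otherwise. Then $\De_\om$ is shellable, and $|\mu(L_\om)|$ is the number of atoms of the external lattice which are contained in $P$.
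\end{prop}
\begin{proof}
A nonempty flat lies in $L_\om$ exactly when its least element is in $P$. Label a cover $F\subset G$ by $\min(G-F)$. This is an EL-labeling of the lattice of flats, and the label sets of its decreasing maximal chains are the atoms in question~\cite[Section 7.6]{Bj92}. On the increasing chain from $F$ to $G$, every flat after $F$ has least element $\min G$. So the labeling restricts to an EL-labeling of $L_\om$. On a decreasing chain the labels are the least elements of the flats, so the chain lies in $L_\om$ exactly when its labels lie in $P$.
\end{proof}

For the second example, let $e_0,e_1,e_2,e_3$ be a basis of $\F_2^4$. Take the following eight vectors and weights, where $i=1,2,3$.
\[
\begin{array}{c|cccc}
\mbox{vector}& a_i=e_i & b_i=e_0+e_i & o=e_0 & x=e_1+e_2+e_3\\ \hline
\mbox{weight}& 2&2&-5&-7
\end{array}
\]
The weight is balanced, since a set of weight zero must contain both or neither of $o$ and $x$.

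\begin{prop}\label{RP2}
For this matroid of rank four, $\De_\om$ is homotopy equivalent to the real projective plane. So Conjecture~\ref{MZ} is false.
\end{prop}
\begin{proof}
Think of $P$ as the vertex set of an octahedron with $a_i$ opposite $b_i$. The proper flats spanned by subsets of $P$ are as follows.
\begin{center}
\begin{tabular}{l|c|r}
flat&number&weight\\ \hline
a vertex&6&2\\
an edge&12&4\\
a diagonal $\{a_i,b_i,o\}$&3&$-1$\\
a square $\{a_i,b_i,a_j,b_j,o\}$&3&3\\
a triangle with an odd number of $b$'s&4&6\\
a triangle with an even number of $b$'s, together with $x$&4&$-1$
\end{tabular}
\end{center}
Those of positive weight form the face poset of a regular cell complex with 6 vertices, 12 edges, 3 squares and 4 triangles. Each edge lies in one square and one triangle, and the link of each vertex is a 4-cycle. So this is a closed connected surface of Euler characteristic $6-12+7=1$. Now apply Lemma~\ref{retract}.
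\end{proof}

\section{A complex of Chow rings}\label{s:complex}

By Proposition~\ref{RP2}, a proof that the lower homology of $\De_f$ vanishes has to distinguish between coefficient fields. Ours uses positivity over $\R$.

A \emph{flag} is a chain $\rho=\{F_1\subset\cdots\subset F_k\}$ of proper flats, possibly empty. Its \emph{minors} are the matroids $(M|F_{i+1})/F_i$ for $0\le i\le k$, where $F_0=\emptyset$ and $F_{k+1}=E$. The \emph{Chow ring} $A$ of $M$ is the commutative graded $\R$-algebra with a generator $x_F$ of degree one for each proper flat, subject to
\[
x_Fx_G=0\quad(F,G\mbox{ incomparable}),\qquad
\sum_{F\ni e}x_F=\sum_{F\ni e'}x_F\quad(e,e'\in E).
\]
Put $x_\rho=\prod_{F\in\rho}x_F$ and $A_\rho=A/\operatorname{ann}(x_\rho)$. There is a linear map $\deg:A\to\R$, zero outside $A^d$, with $\deg x_\rho=1$ for each maximal flag $\rho$.

Fix a strictly submodular function $c$ with $c(\emptyset)=c(E)=0$, and let
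\[
\ell=\sum_F c(F)x_F .
\]
For the empty flag, the next result is~\cite[Theorem 1.4]{AHK}. For other flags see~\cite[Section 7]{AHK}, \cite[Section 2]{BHMPW} and~\cite[Section 5]{ADH}.

\begin{thm}[Adiprasito, Huh, and Katz]\label{HR}
The graded ring $A_\rho$ is the tensor product of the Chow rings of the minors of $\rho$. Its top degree is $d-|\rho|$. If $k=d-|\rho|-2j\ge0$, then the following hold.
\begin{itemize}
\item[\rm(a)] Multiplication by $\ell^k$ is a bijection $A_\rho^j\to A_\rho^{j+k}$.
\item[\rm(b)] If $0\ne a\in A^j_\rho$ and $\ell^{k+1}a=0$, then $(-1)^j\deg(x_\rho\ell^ka^2)>0$.
\end{itemize}
In particular, the pairing $(a,b)\mapsto\deg(x_\rho ab)$ on $A_\rho$ is nondegenerate.
\end{thm}

Assume also that $c(F)\neq0$ for each proper flat $F$, and call $F$ \emph{positive} or \emph{negative} accordingly. Let $n(\rho)$ be the number of negative flats in $\rho$.

Let $\Lambda$ be the exterior algebra with a generator $\theta_F$ for each proper flat, and write $\theta_\rho=\theta_{F_1}\cdots\theta_{F_k}$. Define
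\[
K=\bigoplus_\rho\, x_\rho A\otimes\theta_\rho\ \subseteq\ A\otimes\Lambda .
\]
The summand for $\rho$ is a copy of $A_\rho$, and we write $[a]_\rho=x_\rho a\otimes\theta_\rho$. For $a\in A_\rho^j$, we give $[a]_\rho$ the \emph{degree} $2j+|\rho|$ and the \emph{level} $j+n(\rho)$. Let $K^m$ be the part of degree $m$. Multiplication by $\ell$ raises degree by two and level by one.

Let $\ep_F$ be left multiplication by $x_F\otimes\theta_F$, and let $\iota_F$ be the contraction $\pa/\pa\theta_F$. Both preserve $K$. Indeed, if $F\notin\rho$ and $\rho'=\rho\cup\{F\}$ is a flag, then
\begin{equation}\label{ops}
\ep_F[a]_\rho=\pm[a]_{\rho'}\qquad\mbox{and}\qquad \iota_F[b]_{\rho'}=\pm[x_Fb]_\rho ,
\end{equation}
with the same sign in both equations, and the operators vanish on all other summands. So both raise degree by one. The usual identities in $\Lambda$ give
\begin{equation}\label{cliff}
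\ep_F\ep_G+\ep_G\ep_F=\iota_F\iota_G+\iota_G\iota_F=0,\qquad
\ep_F\iota_G+\iota_G\ep_F=\delta_{FG}\,x_F .
\end{equation}
Now put $s_F=\sqrt{|c(F)|}$ and
\[
\pa=\sum_{c(F)>0}s_F\ep_F+\sum_{c(F)<0}s_F\iota_F,\qquad
\pa'=\sum_{c(F)>0}s_F\iota_F-\sum_{c(F)<0}s_F\ep_F .
\]
Finally, define two symmetric bilinear forms on $K$ by making distinct summands orthogonal and setting
\[
\langle[a]_\rho,[b]_\rho\rangle=\deg(x_\rho ab),\qquad
Q([a]_\rho,[b]_\rho)=(-1)^{n(\rho)}\deg(x_\rho ab).
\]
Each pairs $K^m$ perfectly with $K^{2d-m}$, and $\ell$ is self-adjoint for both.

\begin{lem}\label{basic}
The operators $\pa$ and $\pa'$ commute with $\ell$ and have the following properties.
\begin{itemize}
\item[\rm(a)] The operator $\pa$ preserves level, and $\pa'$ raises it by one.
\item[\rm(b)] We have $\pa^2=0$ and $\pa\pa'+\pa'\pa=\ell$.
\item[\rm(c)] We have $\langle\ep_Fu,v\rangle=\langle u,\iota_Fv\rangle$ and $Q(\pa u,v)=Q(u,\pa'v)$.
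\item[\rm(d)] Replacing every $s_F$ by $1$ in $\pa$ gives an isomorphic complex.
\item[\rm(e)] The part of $H^m(K,\pa)$ of level zero is $\Ht^{m-1}(\De_c;\R)$.
\end{itemize}
\end{lem}
\begin{proof}
All the operators are $A$-linear. Part (a) follows from~\eqref{ops}, and (b) from~\eqref{cliff}. For (c), take $u=[a]_\rho$ and $v=[b]_{\rho'}$ as in~\eqref{ops}. Both sides of the first identity equal $\pm\deg(x_{\rho'}ab)$, and for other pairs of flags both vanish. The second identity follows because $n(\rho')-n(\rho)$ is $1$ for negative $F$ and $0$ for positive $F$. For (d), rescale the generators $\theta_F$.

The elements $[1]_\rho$ with $n(\rho)=0$ form a basis for level zero. When all $s_F=1$, the operator $\pa$ acts on them as the coboundary map of the augmented cochain complex of $\De_c$. This proves (e).
\end{proof}

\section{The vanishing theorem}\label{s:van}

A graded poset is \emph{Cohen--Macaulay over $\Q$} if the order complex of each open interval has reduced rational homology only in its top dimension. We can now state the corrected form of Conjecture~\ref{MZ}.

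\begin{thm}\label{main}
For every loopless matroid of rank $r\ge2$ and every admissible function $f$, the poset $L_f$ is graded of rank $r$ and Cohen--Macaulay over $\Q$. In particular,
\[
\Ht_i(\De_f;\Q)=0\quad\mbox{for }i\ne r-2,\qquad\mbox{and}\qquad(-1)^r\mu(L_f)\ge0 .
\]
\end{thm}

We derive this from two propositions about $K$. The complex $K$ imitates Deligne's weight complex~\cite{De} for a pair of normal crossing divisors. Our argument is a finite-dimensional version of that of Akizuki and Nakano~\cite{AN}, and its geometric model is the logarithmic vanishing theorem of Esnault and Viehweg~\cite{EV}. Laplacians on complexes of Lefschetz modules were used earlier by Guill\'en and Navarro Aznar~\cite{GN} and, in the tropical setting, by Amini and Piquerez~\cite{AP}. The restriction to characteristic zero is also familiar from Garland's method~\cite{Ga}.

\begin{prop}\label{kahler}
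There is an inner product on $K$ for which the spaces $K^m$ are mutually orthogonal and the adjoint $\pa^*$ of $\pa$ satisfies
\[
\ell\,\pa^*-\pa^*\ell=\pa' .
\]
\end{prop}
\begin{proof}
For $k\ge0$, let $V_{k,p}$ be the space of $u\in K^{d-k}$ of level $p$ with $\ell^{k+1}u=0$. By Theorem~\ref{HR}(a), $K$ is the direct sum of the spaces $\ell^iV_{k,p}\cong V_{k,p}$ for $0\le i\le k$. By Theorem~\ref{HR}(b) and the definition of level,
\begin{equation}\label{pos}
(-1)^pQ(u,\ell^ku)>0\qquad\mbox{for }0\ne u\in V_{k,p}.
\end{equation}
Define an invertible operator $*$ and a bilinear form by
\[
*(\ell^iu)=(-1)^p\frac{i!}{(k-i)!}\,\ell^{k-i}u\quad(u\in V_{k,p}),\qquad (v,w)=Q(v,*w).
\]

Let $u\in V_{k,p}$ and $u'\in V_{k',p'}$. For reasons of degree, $(\ell^iu,\ell^{i'}u')$ vanishes unless $2i-k=2i'-k'$, and then it is a multiple of $Q(u,\ell^{(k+k')/2}u')$. This is zero if $k\ne k'$, since that power of $\ell$ kills $u$ or $u'$. It is also zero if $k=k'$ and $p\ne p'$, since in a given degree the flag determines the level. So the summands $\ell^iV_{k,p}$ are mutually orthogonal. The form is symmetric on each, and~\eqref{pos} shows that it is an inner product. By Lemma~\ref{basic}(c) we have $\pa^*=*^{-1}\pa'*$.

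Take $u\in V_{k,p}$. Then $\pa'u$ has degree $d-k+1$ and level $p+1$, and it is killed by $\ell^{k+1}$. Hence
\[
\pa'u=u_0+\ell u_1\qquad\mbox{with }u_0\in V_{k-1,p+1},\ u_1\in V_{k+1,p},
\]
where $u_0=0$ if $k=0$. Note that $\ell^ku_0=0$. For $0\le i\le k$ we obtain
\[
\pa'*(\ell^iu)=(-1)^p\frac{i!}{(k-i)!}\left(\ell^{k-i}u_0+\ell^{k-i+1}u_1\right),
\]
and applying $*^{-1}$ gives
\[
\pa^*(\ell^iu)=-i\,\ell^{i-1}u_0+(k+1-i)\,\ell^iu_1 .
\]
This formula also holds for $i=k+1$, where both sides are zero. Using it for $i$ and $i+1$, we find
\[
(\ell\,\pa^*-\pa^*\ell)(\ell^iu)=\ell^iu_0+\ell^{i+1}u_1=\pa'(\ell^iu).\qedhere
\]
\end{proof}

\begin{prop}\label{vanish}
We have $H^m(K,\pa)=0$ for $m<d$.
\end{prop}
\begin{proof}
The operator $\Box=\pa\pa^*+\pa^*\pa$ is positive semidefinite, and its kernel on $K^m$ is isomorphic to $H^m(K,\pa)$. By Proposition~\ref{kahler} and Lemma~\ref{basic}(b),
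\[
\ell\,\Box-\Box\,\ell=\pa\pa'+\pa'\pa=\ell .
\]
So $\Box v=0$ implies $\Box(\ell v)=-\ell v$, which forces $\ell v=0$. By Theorem~\ref{HR}(a), $\ell$ is injective on $K^m$ when $m<d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $c(\emptyset)=c(E)=0$ and $c(I)=f(I)+\eta\,|I|\,|E-I|$ for all other $I$, where $\eta>0$. The function $|I|\,|E-I|$ is strictly submodular, and lowering the values at $\emptyset$ and $E$ preserves strict submodularity. So $c$ is strictly submodular. For small $\eta$, a proper flat has $c(F)>0$ if $f(F)\ge0$ and $c(F)<0$ otherwise. Thus $\De_c=\De_f$. Proposition~\ref{vanish} and Lemma~\ref{basic}(e) now give $\Ht_i(\De_f;\Q)=0$ for $i<r-2$. In particular, $\De_f$ has a vertex.

An interval $[F,G]$ of $L_f$ is the poset attached to the minor $(M|G)/F$ and the admissible function $I\mapsto f(F\cup I)$. So the same conclusion holds for every interval whose ends differ in matroid rank by at least two. It follows that covers in $L_f$ are covers in the lattice of flats, and that $L_f$ is Cohen--Macaulay over $\Q$.
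\end{proof}

Since rational homology detects connectedness, Theorem~\ref{main} contains Conjecture~\ref{MZ} for $r\le3$. So the rank in Proposition~\ref{RP2} is the smallest possible.

\section{Torsion}\label{s:tor}

Theorem~\ref{main} says that $\Ht_{r-3}(\De_\om;\Z)$ is a finite group. We now show that there is no other restriction on this group, and that neither representability over $\Q$ nor a bound on the rank removes the torsion.

\begin{thm}\label{torsion}
There is a matroid with a balanced weight $\om$ of each of the following kinds.
\begin{itemize}
\item[\rm(a)] For any finite abelian group $G\neq0$, one of rank $r=|G|+2$ with $\Ht_{r-3}(\De_\om;\Z)\cong G$.
\item[\rm(b)] One of rank five on $13$ elements, representable over $\Q$, with $\Ht_2(\De_\om;\Z)\cong\Z/2$.
\item[\rm(c)] For any prime $p$, one of rank four, representable over $\F_p$, such that $\Ht_1(\De_\om;\Z)$ has an element of order $p$.
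\end{itemize}
In particular, none of these complexes is shellable.
\end{thm}

The first two parts use the same lemma. Let $G$ be an abelian group of order $u\ge2$, let $k\ge3$, and write $[k]=\{1,\ldots,k\}$. Suppose that $M$ has rank $k+1$ and ground set $P\uplus\{o\}\uplus X$, where $P=[k]\times G$. Suppose further that each $(\{i\}\times G)\cup o$ is a line with $u+1$ points, that these $k$ lines span $M$, and that no element of $X$ is in the span of $k-1$ of them. For $a\in G^k$ we have the \emph{transversal}
\[
T(a)=\{(1,a_1),\ldots,(k,a_k)\}.
\]

\begin{lem}\label{spike}
Let $\om$ be a balanced weight which is $1$ on $P$, is negative on $X$, and satisfies $-2u<\om(o)<-u$. Suppose that the closure of $T(a)$ has positive weight exactly when $a_1+\cdots+a_k=0$. Then $\Ht_{k-2}(\De_\om;\Z)\cong G$.
\end{lem}
\begin{proof}
Each $T(a)\cup o$ is a base. So a subset of $P$ either lies in a transversal or spans the same flat as the lines it meets. The poset of Lemma~\ref{retract} therefore consists of
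\begin{itemize}
\item[1.] the nonempty proper subsets of transversals,
\item[2.] the flats $F_J=(J\times G)\cup o$ with $2\le|J|\le k-1$, and
\item[3.] the closures of the $T(a)$ with $a_1+\cdots+a_k=0$.
\end{itemize}
A flat of the third kind is maximal, and below it are the nonempty proper subsets of $T(a)$. So it attaches a $(k-1)$-cell to the order complex of the first two kinds.

Send each set of the first kind having at least two elements to $F_J$, where $J$ indexes the lines it meets. Fix the points and the $F_J$. This map preserves order and moves each flat weakly upward, so it is a homotopy equivalence onto its image. The dual of the image is the face poset of a regular cell complex $Y$. To obtain $Y$, take the boundary of the simplex on $[k]$ and replace the facet opposite $i$ by $u$ copies $D_{i,g}$, one for each $g\in G$. Here $F_J$ corresponds to the face $[k]-J$. The boundary of the cell for $T(a)$ is carried isomorphically onto the sphere formed by the $D_{i,a_i}$.

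Orient the copies as in the boundary of the simplex. Then $\Ht_{k-2}(Y;\Z)$ consists of the sums $\sum n_{i,g}D_{i,g}$ for which $\sum_gn_{i,g}$ is independent of $i$. It is generated by $z=\sum_iD_{i,0}$ and the elements $y_i(g)=D_{i,g}-D_{i,0}$. The group $H$ that we want is its quotient by the relations
\[
z+y_1(a_1)+\cdots+y_k(a_k)=0\qquad\mbox{for }a_1+\cdots+a_k=0 .
\]
In $H$ we have $z=0$, and $y_i(g)=-y_j(-g)$ for $i\ne j$. As $k\ge3$, the element $y(g)=y_i(g)$ is independent of $i$. Taking $a=(g,h,-g-h,0,\ldots,0)$ shows that $y:G\to H$ is a homomorphism, and it is surjective. The map $\sum n_{i,g}D_{i,g}\mapsto\sum n_{i,g}\,g$ is well defined on $H$ and is a left inverse of $y$.
\end{proof}

We now prove the three parts of Theorem~\ref{torsion} in turn.

\paragraph{Lift matroids}
Take $k=u+1$ and $X=\{0\}\times(G-\{0\})$. Regard $(i,g)$ as an edge with gain $g$ from $i$ to $i+1$, on the vertex set $\Z/(k+1)$. Let $M$ be Zaslavsky's complete lift matroid~\cite{Za} of this gain graph, with extra point $o$. Explicitly, the rank of a set $I$ is the graphic rank of $I-o$, increased by one if $I$ contains $o$, or two parallel edges, or a cycle of length $k+1$ whose gains have nonzero sum.

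This matroid has the required form. If $T(a)$ has sum $g$, then its closure is $T(a)$ when $g=0$ and $T(a)\cup\{(0,-g)\}$ otherwise. Put
\[
\om(o)=-u-\frac1u,\qquad \om(x)=-k-\frac1u\quad(x\in X),
\]
and $\om=1$ on $P$. The total weight is $ku-u-(u-1)k-1=0$. A set of integer weight contains all or none of the $u$ negative elements, so $\om$ is balanced. Lemma~\ref{spike} now gives part (a). For $G=\Z/2$ this is the example of Proposition~\ref{RP2}.

\paragraph{A rational configuration}
Take $k=4$ and $G=\Z/2$. In $\Q^5$ with basis $e_0,\ldots,e_4$, let
\[
o=e_0,\qquad (i,g)=e_i+(-1)^ge_0,\qquad x_j=e_1+e_2+e_3+e_4-2e_j ,
\]
for $i,j\in[4]$, and let $X=\{x_1,\ldots,x_4\}$. No $x_j$ is in the span of three of the lines. The transversal $T(a)$ spans the hyperplane $y_0=\sum_i(-1)^{a_i}y_i$. So it spans $x_j$ exactly when $x_j$ is orthogonal to $v=\sum_i(-1)^{a_i}e_i$.

If $a$ has even sum, then $v$ and $x_j$ differ in an odd number of signs and are not orthogonal. If $a$ has odd sum, then $v=\pm x_j$ for some $j$, and $v$ is orthogonal to the other three. Put $\om=1$ on $P$, $\om(o)=-12/5$ and $\om(x_j)=-7/5$. The total weight is zero. All five negative weights are congruent to $3/5$ modulo $1$, so $\om$ is balanced. Since $4-21/5<0$, Lemma~\ref{spike} gives part (b).

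\paragraph{Affine spaces}
Let $P=\F_p^3$, viewed inside its projective closure. In the plane at infinity, let $S$ consist of the $p+1$ points of a nonsingular conic and the intersection point of two of its tangents. No four points of $S$ are collinear, and there are at most $(p-1)/2$ collinear triples. Let $X$ consist of the other $p^2-1$ points at infinity, and let $M$ be the matroid of $P\cup X$. Put $\om=1$ on $P$ and $\om=-p^3/(p^2-1)$ on $X$. This is balanced because $p^3$ and $p^2-1$ are coprime.

The flats spanned by subsets of $P$ correspond to affine subspaces. A line has positive weight exactly when its direction is in $S$. A plane has positive weight exactly when at most $p-1$ of its $p+1$ directions are in $X$. So the poset of Lemma~\ref{retract} consists of the affine points, lines and planes whose direction spaces are spanned by members of $S$.

Regard each $s\in S$ as a one-dimensional subspace of $\F_p^3$. Consider the families of linear forms $\lambda_s:s\to\F_p$ such that, for each collinear triple, the three forms extend to one form on their span. These families make up a space of dimension at least $p+2-(p-1)/2>3$. So we can choose one that does not extend to a linear form on $\F_p^3$.

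For each subspace $U$ in our poset, choose an affine function $g_U:U\to\F_p$ whose linear part agrees with $\lambda_s$ for every direction $s\in S$ of $U$. If $U\subset U'$, then $g_{U'}|_U-g_U$ is constant, and these constants form a 1-cocycle on the order complex. Suppose it were a coboundary. After adding constants to the $g_U$, we would have a function $g$ on $\F_p^3$ with $g(y+v)-g(y)=\lambda_s(v)$ for all $y$ and all $v\in s\in S$. Since $S$ spans, $g-g(0)$ would be a linear form extending the family, a contradiction.

Thus $H^1(\De_\om;\F_p)\ne0$. As $\Ht_1(\De_\om;\Z)$ is finite by Theorem~\ref{main}, its order is divisible by $p$. This proves part (c) and completes the proof of Theorem~\ref{torsion}.\qed

\section{Applications}\label{s:app}

\paragraph{The M\"obius function}
So far we have used only level zero of $K$. The other levels give an upper bound for the M\"obius function. Let $\beta(M)$ be Crapo's beta invariant, which counts the bases with one internally active element and no externally active element. Let $H_\rho(q)$ be the Hilbert series of $A_\rho$. For a balanced weight $\om$, define integers $h_p$ by
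\begin{equation}\label{hp}
\sum_{p=0}^dh_pq^p=\sum_\rho(-1)^{d-|\rho|}q^{n(\rho)}H_\rho(q),
\end{equation}
where $n(\rho)$ counts the flats of negative weight in $\rho$.

\begin{thm}\label{hodge}
The $h_p$ are nonnegative and have sum $\beta(M)$. Also $h_0=|\mu(L_\om)|$ and $h_d=|\mu(L_{-\om})|$. Consequently
\[
|\mu(L_\om)|+|\mu(L_{-\om})|\le\beta(M).
\]
\end{thm}
\begin{proof}
Perturb $\om$ and $-\om$ as in the proof of Theorem~\ref{main}. By Lemma~\ref{basic}(d), the resulting differentials on $K$ may be taken to be
\[
\pa_+=\sum_{\om(F)>0}\ep_F+\sum_{\om(F)<0}\iota_F,\qquad
\pa_-=\sum_{\om(F)>0}\iota_F+\sum_{\om(F)<0}\ep_F .
\]
By Lemma~\ref{basic}(c) they are adjoint for $\langle\ ,\ \rangle$. So $H^m(K,\pa_+)$ is dual to $H^{2d-m}(K,\pa_-)$. Applying Proposition~\ref{vanish} to both shows that $H^m(K,\pa_+)=0$ for $m\neq d$. Taking Euler characteristics level by level, we see that $h_p$ is the dimension of level $p$ of $H^d(K,\pa_+)$.

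Each $H_\rho$ is monic of degree $d-|\rho|$ with constant term $1$. So only flags of positive flats contribute to $h_0$ in~\eqref{hp}, and only flags of negative flats contribute to $h_d$. This gives $h_0=(-1)^r\mu(L_\om)$ and $h_d=(-1)^r\mu(L_{-\om})$.

Finally, let $H_M$ be the Hilbert series of the Chow ring, with value $1$ for the empty matroid, and let $\bar\chi_M$ be the reduced characteristic polynomial. By~\cite{FMSV} we have $H_M=\sum_{F}\bar\chi_{M|F}H_{M/F}$, summed over nonempty flats. Inverting this in the incidence algebra gives $\bar\chi_M=\sum_\rho(-1)^{|\rho|}H_\rho$. So~\eqref{hp} at $q=1$ equals $(-1)^d\bar\chi_M(1)=\beta(M)$.
\end{proof}

For example, both M\"obius functions vanish if $M$ is disconnected. If $M$ is series-parallel then $\beta(M)=1$, so at least one of them vanishes for every balanced weight.

\paragraph{Bergman fans}
The \emph{Bergman fan} $\Sigma_M\subset\R^E/\R(1,\ldots,1)$ has a cone for each flag, spanned by the characteristic vectors of its flats. It has dimension $d$, and its linear functionals are the weights with sum zero.

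Let $\Sigma$ be any fan of pointed cones, and let $\phi$ be a linear functional which is nonzero on each ray. The \emph{positive link} is the link of the origin in the subfan of cones all of whose rays are positive. It is homotopy equivalent to the set of points of $\Sigma$ where $\phi>0$. Indeed, a cone on which $\phi$ takes both signs can be pushed onto its boundary in the direction $-v$, where $v$ is a relatively interior vector with $\phi(v)=0$. So the homotopy type depends only on $\phi$ and the support of $\Sigma$. The positive link of $\Sigma_M$ is $\De_\phi$, and that of a product of fans is the join of those of the factors.

A set is a flat of a parallel connection exactly when it meets each of the two matroids in a flat. It follows that a product of Bergman fans is linearly isomorphic, as a set, to the Bergman fan of a parallel connection. Apply this to $j$ copies of the example in Proposition~\ref{RP2}, and perturb the weight slightly to make it balanced. We obtain a join of $j$ projective planes, so the conjectured connectivity can fail by an unbounded amount.

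\begin{cor}\label{join}
For every $j\ge1$ there is a binary matroid of rank $3j+1$ with a balanced weight $\om$ such that $\Ht_{2j-1}(\De_\om;\Z)\cong\Z/2$.\qed
\end{cor}

\paragraph{The tropical Lefschetz theorem}
A \emph{smooth tropical variety} of dimension $d$ in $\R^N$ is a finite rational polyhedral complex $X$ whose local cone at each point is integrally isomorphic to the support of a Bergman fan of dimension $d$. A \emph{tropical hypersurface} $H$ is the set where a maximum of finitely many affine functions with distinct integral linear parts is attained at least twice. We assume that these linear parts affinely span the dual space. Then the components of $\R^N-H$ are open convex polyhedra containing no line. The functions $0,y_1-b_1,\ldots,y_N-b_N$, where the $y_i$ are the coordinates, give a \emph{tropical hyperplane}.

Lefschetz theorems for the homotopy and integral homology of smooth tropical varieties are asserted in~\cite{AB}. The reduction to positive links by Morse theory, used in part (a) below, is the strategy of that paper. All homology here is ordinary singular homology.

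\begin{thm}\label{lef}
\begin{itemize}
\item[\rm(a)] If $X\subseteq\R^N$ is a smooth tropical variety of dimension $d$ and $H$ is a generic translate of a tropical hypersurface, then
\[
H_i(X,X\cap H;\Q)=0\qquad\mbox{for }i\ne d .
\]
\item[\rm(b)] For each finite abelian group $G\neq0$ there is such a pair, with $X$ contractible and $H$ a tropical hyperplane, for which $G$ is a direct summand of $H_{d-1}(X,X\cap H;\Z)$.
\end{itemize}
\end{thm}
\begin{proof}
By excision, $H_*(X,X\cap H)$ is the direct sum, over the components $C$ of $\R^N-H$, of the groups
\[
H_*(X,X-C)=H_*(X\cap\bar C,X\cap\pa C).
\]

(a) Fix $C$. A complex of polyhedra containing no lines deformation retracts onto its bounded cells, compatibly with subcomplexes. So our group is computed by the cellular complex on the bounded cells $\sigma\cap\bar C$, where $\sigma$ is a cell of $X$ meeting $C$. Choose a generic linear functional $\phi$ which is proper and bounded above on $\bar C$. A cell is bounded exactly when $\phi$ has a minimum on it, and this minimum is attained at a single vertex. Filter the complex by the value of the minimum.

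Let $v$ be a vertex, lying in the relative interiors of a cell $\tau$ of $X$ and a face $D$ of $\bar C$. As $H$ is a generic translate, the direction spaces of $\tau$ and $D$ are complementary. The cells containing $v$ come from the $\sigma\supseteq\tau$. The tangent cone of $\sigma\cap\bar C$ at $v$ is a product $B\times\sigma'$. Here $B$ is the tangent cone of $\tau\cap\bar C$, which does not depend on $\sigma$, and $\sigma'$ is the tangent cone of $\sigma\cap D$. The cones $\sigma'$ form a fan $\Sigma'$ of dimension $d-\dim\tau$. The minimum occurs at $v$ exactly when $\phi$ is positive on the rays of both $B$ and $\sigma'$. So the filtration quotient at $v$ is either zero or the augmented chain complex of the positive link of $\Sigma'$, shifted up by $\dim\tau+1$.

The support of $\Sigma'$ is the quotient of a Bergman fan by a subspace of its lineality space. A Bergman fan is the product of its lineality space with the Bergman fans of the connected components of the matroid~\cite{FS}, and a line is itself a Bergman fan. So the support of $\Sigma'$ is a product of Bergman fans. By Theorem~\ref{main} and the K\"unneth formula for joins, its positive link has reduced rational homology only in dimension $d-\dim\tau-1$. Hence every filtration quotient has rational homology only in degree $d$, and so does the whole complex.

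(b) Take $M$ and $\om$ from Theorem~\ref{torsion}(a), and let $X=\Sigma_M$. The functionals having the same sign as $\om$ on every ray form an open cone. Like any nonempty open cone, it contains a basis $y_1,\ldots,y_N$ of the lattice of integral functionals. Use these as coordinates, and let $H$ be the tropical hyperplane given by generic $b_i>0$. Let $C$ be the component where $y_i<b_i$ for all $i$.

Shrinking the coefficients of the negative rays to zero weakly increases every $y_i$. So $X-C$ deformation retracts onto its intersection with the positive subfan, which is homeomorphic to $\De_\om\times[1,\infty)$. Since $X$ is a cone,
\[
H_{d-1}(X,X-C;\Z)\cong\Ht_{r-3}(\De_\om;\Z)\cong G .\qedhere
\]
\end{proof}

For $G=\Z/2$ we obtain a contractible smooth tropical threefold with a generic hyperplane section that is not simply connected. Using Theorem~\ref{torsion}(b) instead shows that the integral Lefschetz theorem fails even for the tropicalization of the complement of a hyperplane arrangement defined over $\Q$.

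\section{Open problems}

We do not know whether Conjecture~\ref{MZ} holds for graphic or regular matroids. We also do not know whether odd torsion can occur for a matroid representable in characteristic zero.

Let $\kappa(r)$ be the largest integer such that $\De_\om$ is $\kappa(r)$-connected for all matroids of rank $r$ and all balanced weights. Our results give $\kappa(r)\ge0$ for $r\ge3$ and $\kappa(3j+1)\le2j-2$. Does $\kappa(r)$ tend to infinity? For $r\ge4$ the fundamental group of $\De_\om$ has finite abelianization. Can the group itself be infinite?

Finally, Theorem~\ref{hodge} suggests that a balanced weight divides the $\beta(M)$ bases of internal activity one and external activity zero into classes of sizes $h_0,\ldots,h_d$. A natural rule for doing so would extend the count in Proposition~\ref{lex} to general weights. By Theorem~\ref{torsion}, such a rule cannot always come from a shelling of $\De_\om$.

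\end{document}
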